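\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\HH}{\mathbb H}
\newcommand{\RP}{\mathbb{RP}}

\begin{document}

\title{On Generic Uniqueness and Local Maxima in the Space of Yamabe Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 4$, we construct smooth conformal classes which are local maxima of the Yamabe constant but contain no Einstein metric. The underlying manifolds are products of a surface of large genus with $\RP^{n-2}$. We also give generic uniqueness a sharp form for all $n\geq 3$: away from countably many analytic hypersurfaces in the space of metrics, the unit volume metrics of constant scalar curvature in a conformal class are non-degenerate and have distinct scalar curvatures.
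\end{abstract}

\maketitle

\section{Introduction.}

Throughout, $M$ is a closed connected manifold of dimension $n\geq 3$. The Yamabe constant of a metric $g$ on $M$ depends only on the conformal class $[g]$, and is defined by
$$Y(g)=\inf_{\tilde g\in[g]}\cS(\tilde g),\qquad \cS(\tilde g)={\rm vol}(\tilde g)^{-(n-2)/n}\int_M s_{\tilde g}\,dV_{\tilde g},$$
where $s$ is the scalar curvature. For smooth $g$ the infimum is attained, cf.\ [10]. A minimizer of unit volume is called a Yamabe metric; it has constant scalar curvature $Y(g)$. A metric of constant scalar curvature $s$ is non-degenerate if $s/(n-1)$ is not a positive eigenvalue of $-\Delta$.

When $Y\leq 0$, each class contains just one Yamabe metric, and the local maxima of $Y$ are Einstein, cf.\ [4]. When $Y>0$ uniqueness may fail. One would then like to know how often it fails, and whether local maxima are still Einstein. Anderson [3] considered both questions. Theorem 1.1 of [3] states that uniqueness holds on an open and dense set of classes. Theorem 1.2 of [3] shows that a local maximum is Einstein if its class contains at most two Yamabe metrics, and it is asked there whether this hypothesis can be removed. Macbeth [11] later showed that, at a maximum, a weighted average of the trace-free Ricci tensors of the Yamabe metrics vanishes. We know of no further progress on this question.

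In this paper we determine the codimension of the set where uniqueness fails, and show that the answer to the second question is negative in all dimensions $n\geq 4$. Fix $\alpha\in(0,1)$, and let $\mathbb M$ be the open set of metrics in the $C^{2,\alpha}$ closure of the smooth symmetric bilinear forms on $M$. By a hypersurface we mean a real-analytic submanifold of $\mathbb M$ of codimension one.

\begin{theorem}\label{t1}
There is a countable union $\mathcal W$ of hypersurfaces such that, for every $g\in\mathbb M\setminus\mathcal W$, the unit volume metrics of constant scalar curvature in $[g]$ are all non-degenerate, and no two of them have the same scalar curvature. In particular, the smooth metrics whose class has a unique and non-degenerate Yamabe metric form an open and dense set, whose complement lies in $\mathcal W$.
\end{theorem}

Codimension one is optimal: on $\RP^n\#\RP^n$, the metrics with more than one Yamabe metric in their class disconnect a convex open subset of $\mathbb M$. Generic non-degeneracy, without the bound on the codimension, goes back to Schoen [14], cf.\ also [9], [8]. Our proof is independent of the uniqueness argument in [3]. That argument rests on [3, Lemma 2.5], according to which distinct Yamabe metrics give distinct first variations of $Y$. This can fail, as we show in Remark \ref{r}. We use the second variation instead.

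The main result is the following.

\begin{theorem}\label{t2}
For every $n\geq 4$ there is an $R>0$ with the following property. If a closed oriented surface $\Sigma$ has a hyperbolic metric of injectivity radius at least $R$, then $M=\Sigma\times\RP^{n-2}$ carries a smooth Yamabe metric $\gamma$ of positive scalar curvature such that
$$Y(g)\leq Y(\gamma)$$
for all $g$ in a $C^{2,\alpha}$ neighborhood of $\gamma$. The class $[\gamma]$ contains no Einstein metric.
\end{theorem}

By residual finiteness, every closed hyperbolic surface has finite covers of this kind. The last assertion is immediate from Myers' theorem, since $\pi_1(M)$ is infinite. By [3, Theorem 1.2], the class $[\gamma]$ contains at least three Yamabe metrics. We will also see that $Y$ is not differentiable at $\gamma$, which answers another question in [3]. The method does not cover $n=3$, and we do not decide whether a \emph{global} maximum must be Einstein [11, Question 1.3].

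The starting point is the space $\HH^2\times\RP^{n-2}$. It is conformal to $(S^n\setminus S^1)/\mathbb Z_2$, and so has an Einstein minimizer centered at each point of $\HH^2$. We maximize $Y$ over a compact set of metrics on $M$ which are locally close to this model. The stability of the round sphere, applied at all the centers, prevents the local geometry from leaving the model without lowering $Y$. The work lies in showing that the maximum is attained in the interior of the set. The estimates for this must be independent of the genus, and of where the Yamabe metrics concentrate.

Several ingredients come from elsewhere. The spaces $\HH^k\times S^{n-k}$ are the models in the surgery theory of Ammann, Dahl and Humbert [2]. The comparison with a covering is a version of Aubin's lemma, cf.\ [1], and the test function is of the type used by Brendle [5]. The use of the Hahn--Banach theorem follows Macbeth [11], who adapted it from work of Nadirashvili and of Fraser and Schoen on eigenvalues.

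\section{Proofs of the Results.}

Set $p=2n/(n-2)$ and $c_n=4(n-1)/(n-2)$, and let $\gamma_0$ be the unit round metric on $S^n$. For a metric $g$ of class $C^{2,\alpha}$, put
$$Q_g(u)=\|u\|_{L^p}^{-2}\int (c_n|du|^2+s_gu^2)\,dV_g,$$
so that $Q_g(u)=\cS(u^{p-2}g)$ for $u>0$. The unit volume metrics of constant scalar curvature $\lambda$ in $[g]$ correspond to the positive solutions of
\begin{equation}\label{yam}
-c_n\Delta u+s_gu=\lambda u^{p-1},\qquad \int u^p\,dV_g=1.
\end{equation}
Let $\Lambda(g)$ be the set of solutions with $\lambda=Y(g)$. Suppose $Y(g)<Y(\gamma_0)$; for smooth $g$ this excludes only the round class. Then $\Lambda(g)$ is non-empty, and if $g_i\to g$ in $C^{2,\alpha}$, any sequence $u_i\in\Lambda(g_i)$ subconverges in $C^{2,\alpha}$ to an element of $\Lambda(g)$, cf.\ [10], [15, Ch.\ V].

Write $z$ for the trace-free Ricci tensor, $D_0^2$ for the trace-free Hessian, $T^\circ$ for the trace-free part of $T$, and $\delta=-{\rm div}$. For $u>0$ define
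\begin{equation}\label{Z}
Z_u=u^2z_{u^{p-2}g}=u^2z_g-D_0^2(u^2)+c_n(du\otimes du)^\circ .
\end{equation}
If $u$ solves \eqref{yam}, or if $k$ is trace-free, the first variation formula for $\cS$ gives
\begin{equation}\label{var}
\frac{d}{dt}Q_{g+tk}(u)\Big|_{t=0}=-\|u\|_{L^p}^{-2}\int\langle Z_u,k\rangle\,dV_g .
\end{equation}
Together with the compactness above, this yields, for $Y(g)<Y(\gamma_0)$,
\begin{equation}\label{dan}
\frac{d}{dt}^{+}Y(g+tk)\Big|_{t=0}=\min_{u\in\Lambda(g)}\Big(-\int\langle Z_u,k\rangle\,dV_g\Big),
\end{equation}
cf.\ [3], [11]. We denote the linearization of $z$ by $z'$. Its principal symbol at a covector $\zeta$ acts as $\frac12|\zeta|^2$ on trace-free forms annihilating $\zeta$, cf.\ [4, 1.174].

The proof of Theorem \ref{t1} uses two lemmas. The first is a standard type of stratification argument.

\begin{lemma}\label{strat}
Let $G(g,w)$ be a real-analytic map from an open subset of $\mathbb M\times E$ to $E'$, where $E,E'$ are separable Banach spaces and $D_wG$ is Fredholm. Suppose that on no non-empty open subset of $\mathbb M$ is there an analytic map $g\mapsto w(g)$ with $G(g,w(g))=0$. Then the set of $g$ for which $G(g,\cdot)$ has a zero lies in a countable union of hypersurfaces.
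\end{lemma}

\begin{proof}
By Lyapunov--Schmidt reduction and separability, we may assume that $E=\mathbb R^d$, that $E'$ is finite dimensional, and that the domain is a product of connected sets. Replacing $G$ by $|G|^2$, we may take $G$ real valued. By hypothesis $G\not\equiv0$. We use induction on $d$.

If $d=0$, then $G$ vanishes to finite order at each zero. So each zero lies in a hypersurface $\{G_1=0,\ dG_1\neq0\}$, where $G_1$ is an iterated derivative of $G$ in directions from a fixed countable dense set.

If $d>0$, choose $w_0$ with $G(\cdot,w_0)\not\equiv0$. The $g$ with $G(g,\cdot)\equiv0$ are zeros of $G(\cdot,w_0)$, and are covered by the case $d=0$. For any other $g$, each zero $(g,w)$ lies in a set $\{\partial_w^\beta G=0,\ \partial_{w_j}\partial^\beta_wG\neq0\}$. Such a set is a countable union of graphs, on which $w_j$ is an analytic function of $g$ and the remaining $d-1$ variables. Apply the induction hypothesis to the restrictions of $G$ to these graphs.
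\end{proof}

\begin{lemma}\label{osc}
Suppose $g\mapsto\rho(g)\in C^{2,\alpha}$ and $g\mapsto T(g)\in C^{1,\alpha}$ are $C^1$ maps on an open subset of $\mathbb M$, with
$$\rho z_g-D_0^2\rho+T=0.$$
Then $\rho(g)=0$ for every smooth $g$ in this set.
\end{lemma}

\begin{proof}
Near any point, choose a smooth function $x$ with $dx\neq0$ and a smooth trace-free form $e\neq0$ with $e(\nabla x,\cdot)=0$. This is possible since $n\geq3$. For a cutoff function $\chi$, let $w_\nu=\chi\cos(\nu x)e$. The forms $k=\nu^{-2-\alpha}w_\nu$ are bounded in $C^{2,\alpha}$ as $\nu\to\infty$, and hence so are the derivatives $\dot\rho$ in the directions $k$. Differentiating the equation gives
$$\rho\,z'(k)=D_0^2\dot\rho+\Theta+O(\nu^{-1}),$$
with $\Theta$ bounded in $C^1$. Pair this with $\nu^\alpha w_\nu$ and integrate. Since $\delta w_\nu=\cos(\nu x)\delta(\chi e)$, integration by parts shows that the right side is $O(\nu^{\alpha-1})$. The left side tends to $\frac14\int\rho\chi^2|dx|^2|e|^2$. As $\chi$ is arbitrary, $\rho=0$.
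\end{proof}

\noindent{\bf Proof of Theorem \ref{t1}.}
The first assertion can fail at $g$ in two ways. Either \eqref{yam} has solutions $u_1\neq u_2$ with the same $\lambda$, or it has a solution $u$ for which there is a $v\neq0$ with
\begin{equation}\label{deg}
-c_n\Delta v+s_gv=(p-1)\lambda u^{p-2}v,\qquad\int u^{p-1}v\,dV_g=0 .
\end{equation}
Both are equations of the kind in Lemma \ref{strat}, with $w=(u_1,u_2,\lambda)$ or $w=(u,v,\lambda)$, the functions being taken in the $C^{2,\alpha}$ closure of $C^\infty$. So it suffices to exclude analytic families of solutions over an open set.

In the first case, differentiate $Q_g(u_1)=Q_g(u_2)$ with respect to $g$. Since $u_1,u_2$ are critical points of $Q_g$, \eqref{var} gives $Z_{u_1}=Z_{u_2}$ throughout the family. By \eqref{Z}, this contradicts Lemma \ref{osc} with $\rho=u_1^2-u_2^2$.

In the second case, differentiate the identity $\int v(-c_n\Delta u+su-\lambda u^{p-1})\,dV=0$ in a trace-free direction $k$, holding $v$ fixed. The terms containing $\dot u$ and $\dot\lambda$ vanish by \eqref{deg}. By polarizing \eqref{var}, what remains is $-\frac12\int\langle \frac{d}{dt}Z_{u+tv}|_{t=0},k\rangle\,dV$. Thus $\frac{d}{dt}Z_{u+tv}|_{t=0}=0$ throughout the family, which contradicts Lemma \ref{osc} with $\rho=2uv$.

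At each of its points, a hypersurface is transverse to some smooth direction. So it meets the smooth metrics in a nowhere dense set, and density follows from Baire's theorem. Openness follows from the compactness of minimizers and the implicit function theorem. \qed

\begin{remark}\label{r}
Let $g$ be the product metric on $S^1(L)\times S^{n-1}$, with $L$ large. By [13, \S2], $\Lambda(g)$ consists of the translates of one function $u(t)$ of least period $L$, which is even about its maximum and its minimum. The tensor $Z_u$ is trace-free and $O(n)$-invariant, so equals $f(t)((n-1)dt^2-g_{S^{n-1}})$. It is divergence-free by \eqref{var}, so $f$ is constant. Hence all the translates have the same tensor $Z_u$, contrary to [3, Lemma 2.5].

Exactly two translates $u_1,u_2$ descend to the quotient by $(t,y)\mapsto(-t,-y)$, which is $\RP^n\#\RP^n$. These are the minimizers there, and they are exchanged by the isometry $t\mapsto t+L/2$. Let $U\subset\mathbb M$ be a small ball about the quotient metric, invariant under this isometry. Let $U_i\subset U$ be the set of metrics all of whose minimizers are close to $u_i$. The $U_i$ are open and disjoint, and are exchanged by the isometry. By Theorem \ref{t1} they are non-empty. Every metric in $U\setminus(U_1\cup U_2)$ has at least two minimizers, so the non-unique set disconnects $U$.
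\end{remark}

We now turn to Theorem \ref{t2}, and begin with the model. Let $n\geq4$, let $N=\RP^{n-2}$ with its metric $g_N$ of curvature $1$, and let $g_0$ be the product metric on $X=\HH^2\times N$. Fix $o\in\HH^2$. Let $d$ be the distance to $o$, $B_j=\{d<j\}$, and $\omega=1/\cosh d$. On the double cover $\HH^2\times S^{n-2}$, the metric $\omega^2g_0$ is the round metric $\gamma_0$ on $S^n\setminus S^1$. The deck transformation is the reflection $\iota$ fixing $S^1$, and $\omega$ is the sine of the distance to $S^1$. It follows that
\begin{equation}\label{Y0}
Q_{g_0}(f)\geq Y_0:=2^{-2/n}Y(\gamma_0)\qquad\text{for } f\in C_c^\infty(X).
\end{equation}
Moreover, if $B\subset\HH^2$ is a disc, then by Liouville's theorem the conformal Killing fields of $B\times N$ form the centralizer of $\iota$ in $\mathfrak{so}(n+1,1)$. This is $\mathfrak{so}(2,1)\oplus\mathfrak{so}(n-1)$, so all of them are Killing fields of $g_0$.

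Let $\sigma$ be a smooth hyperbolic metric on $\Sigma$, and let $A$ be a $C^{5,\alpha}$ connection on the trivial $SO(n-1)$ bundle, with curvature $F$. Let $\bar g=g_{\sigma,A}$ be the metric on $M=\Sigma\times N$ for which the projection to $(\Sigma,\sigma)$ is a Riemannian submersion, with fibers $(N,g_N)$ and horizontal distribution $A$. We write
$$\cG(V,\psi)=\cL_V\bar g+\psi\bar g,\qquad \cK(b,a)=\frac{d}{dt}g_{\sigma+tb,A+ta}\Big|_{t=0}.$$
A \emph{bundle field} $(\eta,\xi)$ is the sum of the horizontal lift of a vector field $\eta$ on $\Sigma$ and a vertical field $\xi$ which is Killing on each fiber. For such fields,
\begin{equation}\label{bf}
\cL_{(\eta,\xi)}\bar g=\cK(\cL_\eta\sigma,\ d_A\xi+i_\eta F).
\end{equation}

We use the following form of the $C^{j,\alpha}$ norm. Let $|f|_j$ be the largest of the numbers $\sup|D^if|$, $i\leq j$, and
$$\sup_c\ \ell(c)^{-\alpha}\,|P_cD^jf(c(0))-D^jf(c(1))|,$$
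where $c$ runs over all $C^1$ paths, $\ell(c)$ is the length and $P_c$ is parallel transport. On $M$ this is computed with $\bar g$, and on $\Sigma$ with $\sigma$ and $A$. Only paths with $\ell(c)^\alpha\leq2$ matter. Consequently, changing the metric or the connection by a small amount $\beta$ in $C^{j,\alpha}$, $j\geq1$, changes $|\cdot|_j$ by a factor $1+O(\beta)$.

A \emph{triple} $(\sigma,A,h)$ consists of $\sigma$ and $A$ as above and a $C^{2,\alpha}$ symmetric form $h$ on $M$. Its metric and its \emph{size} are
$$g=\bar g+h,\qquad r=\max(|F|_4,|h|_2).$$
Let $\eps>0$ be small. The triple is \emph{good} if
$$r\leq\eps\qquad\text{and}\qquad Y(g)\geq Y_0-\eps^3 .$$

From now on $C$ and $\theta$ denote positive constants depending only on $n$ and $\alpha$; in particular they do not depend on $\Sigma$. We write $O_j(\beta)$ for a tensor with $|\cdot|_j\leq C\beta$, and $o_j(\eps)$ for one with $|\cdot|_j/\eps\to0$ uniformly as $\eps\to0$. We write $\cN_j$ for a tensor which is $O_j(\eps)$ and has sup norm at most $C\eps^{1+\theta}$. By interpolation, the sup norm here may be replaced by the $L^2$ norm on balls of fixed radius, or by the $C^{j,\alpha/2}$ norm, at the cost of changing $\theta$. Thus an operator of order $i\leq j$ sends $\cN_j$ to $\cN_{j-i}$, and every $\cN_{j+1}$ is $o_j(\eps)$.

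Let a triple of size at most $\eps$ be given, and let $x\in\Sigma$. Choose a Riemannian covering $\HH^2\to\Sigma$ sending $o$ to $x$. Parallel transport along the geodesics issuing from $o$ lifts it to a covering $\Phi_x:X\to M$. In this trivialization and in polar coordinates $(d,\vartheta)$, the connection form is
$$A_x=w\,d\vartheta,\qquad w=\int_0^d f(t,\vartheta)\sinh t\,dt,\qquad f=*F .$$
Using $\partial_\vartheta f=D_\vartheta f-[w,f]$, one finds successively $|\partial_\vartheta^jw|\leq C\eps\sinh^{j+1}d$ for $d\geq1$ and $j\leq2$. On $B_3$, the same formula in normal coordinates gives $A_x=O_4(\eps)$. Hence
\begin{equation}\label{chart}
H:=\Phi_x^*g-g_0\ \text{ is $O(\eps)$ in $C^2(X)$},\qquad
\Phi_x^*\bar g=g_0+\cK(0,A_x)+O_4(\eps^2)\ \text{ on } B_3\times N .
\end{equation}
These charts make all the local elliptic estimates below uniform.

\begin{lemma}\label{test}
If a triple has size at most $\eps$ and $Y(g)>0$, then $Y(g)\leq Y_0+C\eps^3$. If it is good, then in each chart $\Phi_x$, on $B_2\times N$,
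\begin{equation}\label{loc}
h=\cG(V_x,\psi_x)-\cK(0,A_x)+\cN_2,\qquad V_x=O_3(\eps),\quad\psi_x=O_2(\eps).
\end{equation}
\end{lemma}

\begin{proof}
Given $f\in C_c^\infty(X)$, let $u^2$ be the sum of $f^2$ over the fibers of $\Phi_x$. Then $\int su^2=\int sf^2$, $\int|du|^2\leq\int|df|^2$ and $\int u^p\geq\int|f|^p$. Since $Y(g)>0$, it follows that $Y(g)\leq Q_{g_0+H}(f)$. Lifting to the sphere and setting $\tilde H=\omega^2H$, we get
\begin{equation}\label{cov}
Y(g)\leq2^{-2/n}Q_{\gamma_0+\tilde H}(f)
\end{equation}
for $\iota$-invariant $f$ supported away from $S^1$.

With respect to $\gamma_0$ we have $|D^j\tilde H|\leq C\eps\omega^{-j}$ for $j\leq2$. The circle has codimension $n-1\geq3$. Therefore $\tilde H$ is $O(\eps)$ in $L^\infty\cap W^{1,5/2}(S^n)$, the circle has zero capacity, and Hardy's inequality $\int\omega^{-2}f^2\leq C\|f\|^2_{W^{1,2}}$ holds. Integrate by parts to remove the second derivatives of $\tilde H$ from $Q$. The resulting expression is continuous in $f\in W^{1,2}(S^n)\setminus\{0\}$, and \eqref{cov} extends to all invariant $f$ in this space.

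Decompose
$$\tilde H=\cL_V\gamma_0+\psi\gamma_0+e,$$
with $e$ transverse-traceless and $V$ orthogonal to the conformal Killing fields. All terms are $\iota$-invariant. By elliptic $L^q$ estimates, $DV$, $\psi$ and $e$ are $O(\eps)$ in $W^{1,5/2}$ and in each $L^q$, $q<\infty$. Take $f=1-\frac{n-2}4\psi$, so that $f^{p-2}(\gamma_0+\tilde H)=\gamma_0+\cL_V\gamma_0+e$ to first order. The metric $\gamma_0$ is critical for $\cS$, and $\cS$ is invariant under diffeomorphisms. By the second variation formula [4, 4.60], the Taylor polynomial of degree two of $Q_{\gamma_0+\tilde H}(f)$ is therefore
$$Y(\gamma_0)-\tfrac14{\rm vol}(\gamma_0)^{-2/p}\int(|De|^2+2|e|^2).$$
This is an identity for smooth $\tilde H$, and extends to $W^{1,2}$ by continuity.

In the numerator of $Q$, each term of the Taylor remainder contains at least three factors from among $\tilde H,\psi,D\tilde H,d\psi$, at most two of which are derivatives. So it is $O(\eps^3)$ by H\"older's inequality. The remainder in the denominator is also $O(\eps^3)$, since $2<p\leq4$. Thus
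$$Y(g)\leq Y_0+C\eps^3-C^{-1}\|e\|^2_{L^2}.$$

This proves the first claim, and for a good triple gives $\|e\|_{L^2}\leq C\eps^{3/2}$. The field $V$ solves the elliptic system $\delta(\cL_V\gamma_0)^\circ=\delta\tilde H^\circ$. Interior Schauder estimates give $V=O_3(\eps)$ on $B_2\times N$. Hence $\psi=O_2(\eps)$ and $e$ is $\cN_2$ there. Dividing by $\omega^2$,
$$H=\cL_Vg_0+(\psi+2V(\log\omega))g_0+\cN_2,$$
and \eqref{loc} follows from \eqref{chart}.
\end{proof}

\begin{lemma}\label{bounds}
There is an $i_0=i_0(n)\in(0,1)$ such that the following hold for small $\eps$.

{\rm (i)} For every good triple, ${\rm inj}(\sigma)\geq i_0$.

{\rm (ii)} If a triple has size at most $\eps$, $Y(g)>0$ and ${\rm inj}(\sigma)\geq i_0$, then $\Lambda(g)\neq\emptyset$. Each $u\in\Lambda(g)$ satisfies $u\leq C$, and $|u|_2\leq C\inf u$ on $B_2\times N$ in each chart $\Phi_x$.

{\rm (iii)} For fixed $\Sigma$, any sequence of good triples subconverges to a good triple in $C^\infty\times C^5\times C^2$, after applying diffeomorphisms of $\Sigma$ and gauge transformations. In the limit, $r$ is lower and $Y$ is upper semicontinuous.
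\end{lemma}

\begin{proof}
(i) Test $Q_g$ with a cutoff function on $\Sigma$ which is $1$ on $B(x,1)$ and supported in $B(x,2)$. By volume comparison, the area $v$ of $B(x,1)$ satisfies $v^{2/p}\leq Cv$. So $v\geq 1/C$, which on a hyperbolic surface bounds the injectivity radius at $x$ from below.

(ii) By Lemma \ref{test}, $Y(g)\leq\frac12(Y_0+Y(\gamma_0))<Y(\gamma_0)$. Suppose a sequence of minimizers, for possibly varying $\Sigma$ and $g$, had $\max u\to\infty$. Rescaling at the maxima would give a positive solution of $-c_n\Delta v=\lambda v^{p-1}$ on $\mathbb R^n$, with $\|v\|_{L^p}\leq1$ and $\lambda<Y(\gamma_0)$. This contradicts the sharp Sobolev inequality, cf.\ [15, Ch.\ V]. So $u\leq C$, and \eqref{yam} is a linear equation with bounded potential. The Harnack inequality and Schauder estimates give the rest.

(iii) By (i) and Mumford's theorem [12], we may assume that the metrics $\sigma$ converge smoothly. By Uhlenbeck's theorem [17] and elliptic regularity in Coulomb gauge, we may assume that the connections are bounded in $C^{5,\alpha}$. Now apply the Arzel\`a--Ascoli theorem. The function $Y$ is upper semicontinuous in $C^2$, being an infimum of continuous functions.
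\end{proof}

\begin{lemma}\label{exist}
For each small $\eps$ there is an $R$ such that, if ${\rm inj}(\Sigma,\sigma)\geq R$, some triple of size at most $\eps$ has $Y(g)\geq Y_0-\eps^3/2$.
\end{lemma}

\begin{proof}
Take $A=0$ and $g=g_c=c^{-1}\sigma+g_N$, where $c<1$ is so close to $1$ that the size is at most $\eps$ and $c^{2/p}Y_0>Y_0-\eps^3/2$. The scalar curvature $s=(n-2)(n-3)-2c$ is positive, even for $n=4$. On $X$, direct comparison with \eqref{Y0} gives $Q_{g_c}\geq c^{2/p}Q_{g_0}\geq c^{2/p}Y_0$.

Consider a sequence of surfaces with injectivity radius tending to $\infty$, whose Yamabe constants $Y_j$ tend to some $\lambda$. Let $u_j$ be minimizers. At a maximum point, $Y_ju_j^{p-2}\geq s>0$. By Lemma \ref{bounds}(ii), the $u_j$, centered at these points, subconverge to a positive solution of $-c_n\Delta u+su=\lambda u^{p-1}$ on $(X,g_c)$. We have $\|u\|_{L^p}\leq1$, and $u\in W^{1,2}(X)$ since $s>0$. Multiplying the equation by $u$ and integrating gives
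$$c^{2/p}Y_0\leq Q_{g_c}(u)=\lambda\|u\|_{L^p}^{p-2}\leq\lambda.$$
The lemma follows.
\end{proof}

The next two lemmas will show that the size of a good triple can be decreased without lowering $Y$, to first order. The first absorbs all of $h$, except for an $\cN_2$ part, into changes of gauge and of $(\sigma,A)$.

\begin{lemma}\label{low}
For every good triple there are $V=O_3(\eps)$, $\psi=O_2(\eps)$, $a=O_5(\eps)$ and a transverse-traceless form $q=O_4(\eps)$ on $(\Sigma,\sigma)$, such that
$$h=\cG(V,\psi)+\cK(q,a)+\cN_2,\qquad F+d_Aa=o_4(\eps).$$
\end{lemma}

\begin{proof}
We first patch together the local decompositions \eqref{loc}. Cover $\Sigma$ by discs $B(x_i,i_0/4)$ with bounded multiplicity, and let $\chi_i$ be a subordinate partition of unity with uniformly bounded derivatives. Write $V_i,\psi_i,A_i$ for the data of \eqref{loc} on $B(x_i,i_0)$. We regard $A_i$ as the difference of $A$ and a flat connection, so that $d_AA_i=F+O_3(\eps^2)$.

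Let $B$ be a disc of radius $i_0/4$ centered in $B(x_i,i_0/4)\cap B(x_j,i_0/4)$. By the Poincar\'e lemma, $A_i-A_j=d_A\xi+O_2(\eps^2)$ on $B$, with $\xi=O_3(\eps)$. By \eqref{bf} and \eqref{loc}, the field $W=V_i-V_j-(0,\xi)$ satisfies
$$\cG(W,\psi_i-\psi_j)=\cN_2 .$$
In particular $(\cL_Wg_0)^\circ$ is $\cN_2$ in the chart $\Phi_{x_i}$. Korn's inequality for this operator [6] states that the $W^{1,2}$ distance from $W$ to the conformal Killing fields is at most $C\|(\cL_Wg_0)^\circ\|_{L^2}$. On $B\times N$ these fields are Killing, and hence are bundle fields. So $W$ is a Killing field of $g_0$ of size $O(\eps)$, plus an $\cN_3$. Let $\Pi$ be the fiberwise $L^2$ projection onto bundle fields. We conclude that
$$(1-\Pi)(V_i-V_j)=\cN_3,\qquad\psi_i-\psi_j=\cN_2 .$$

Set $V'=\sum\chi_i(1-\Pi)V_i$ and $\psi=\sum\chi_i\psi_i$, and write $\Pi V_j=(\eta_j,\xi_j)$. Over the $j$th disc,
$$h-\cG(V',\psi)=\cK(\cL_{\eta_j}\sigma,\ d_A\xi_j-A_j)+\cN_2 .$$
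Fiberwise projection gives a bounded left inverse of $\cK$. Applying it to the left side defines global tensors $b,a_0=O_2(\eps)$, with
$$h=\cG(V',\psi)+\cK(b,a_0)+\cN_2 .$$
Locally, $b=\cL_{\eta_j}\sigma+\cN_2$ and $a_0=d_A\xi_j-A_j+\cN_2$. Hence, if $K'$ is the linearized Gauss curvature,
$$K'(b)=\cN_0,\qquad F+d_Aa_0=\cN_1 .$$

It remains to regularize $b$ and $a_0$. On a hyperbolic surface, $\delta(\cL_\eta\sigma)^\circ=D^*D\eta+\eta$. By the maximum principle and Schauder estimates, the solution of $\delta(\cL_\eta\sigma)^\circ=\delta b^\circ$ is $O_3(\eps)$. Thus
$$b=\cL_\eta\sigma+f\sigma+q,$$
with $f=O_2(\eps)$ and $q$ transverse-traceless. By ellipticity $q$ is smooth and $O_4(\eps)$. Since $K'(b)=f-\frac12\Delta f$, the maximum principle shows that $f$ is $\cN_2$.

Next, let $\mathcal R=(1+D^*D)^{-1}$, acting on $0$-forms and $2$-forms with values in the adjoint bundle. It does not increase sup norms, and $|\mathcal Rf|_{j+2}\leq C|f|_j$ for $j\leq3$. Put
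$$\xi=\mathcal Rd_A^*a_0=O_3(\eps),\qquad\beta=\mathcal R(F+d_Aa_0)=\cN_3,\qquad a_1=a_0-d_A\xi-d_A^*\beta .$$
Then
$$d_A^*a_1=\xi-d_A^*d_A^*\beta,\qquad F+d_Aa_1=\beta-d_Ad_A\xi .$$
The operators $d_Ad_A$ and $d_A^*d_A^*$ are brackets with $F$. So $F+d_Aa_1=\cN_3$, and $a_1=O_4(\eps)$ by the ellipticity of $d_A\oplus d_A^*$. Repeat this step with $a_1$ in place of $a_0$. It produces $\xi'=O_5(\eps)$, $\beta'=\cN_5$ and $a=O_5(\eps)$, with
$$F+d_Aa=\beta'+O_4(\eps^2)=o_4(\eps),\qquad a_0=a+d_A(\xi+\xi')+\cN_2 .$$
By \eqref{bf}, the lemma holds with $V=V'+(\eta,\xi+\xi')$.
\end{proof}

The remaining part of $h$ is removed by a variation which does not lower a prescribed average of the energies of the minimizers. For a probability measure $\mu$ on $\Lambda(g)$, \eqref{Z} gives
\begin{equation}\label{Zmu}
Z_\mu:=\int Z_u\,d\mu=\rho z_g-D_0^2\rho+c_nT^\circ,\qquad\rho=\int u^2d\mu,\quad T=\int du\otimes du\,d\mu .
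\end{equation}

\begin{lemma}\label{high}
Given a good triple, let $h_1=h-\cG(V,\psi)-\cK(q,a)$ be the remainder in Lemma \ref{low}. For every probability measure $\mu$ on $\Lambda(g)$, there are $k=O_2(\eps)$, $V'=O_3(\eps)$ and $\psi'=O_2(\eps)$ such that
$$\int\langle Z_\mu,k\rangle\,dV_g\leq0,\qquad h_1+k=\cG(V',\psi')+o_2(\eps).$$
The estimates are independent of $\mu$.
\end{lemma}

\begin{proof}
Fix small concentric coordinate balls $\Omega'\Subset\Omega\Subset X$, centered at a point $y\in\{o\}\times N$. By Lemma \ref{bounds}(i), there are charts $\Phi_x$, each composed with an isometry of $N$, which embed $\Omega$ in $M$ with bounded multiplicity of the images, and for which the images of $\Omega'$ support a partition of unity with terms $\chi=O_4(1)$. It suffices to work in one such chart, and to prove the lemma with $\chi h_1$ in place of $h_1$ and with $k,V',\psi'$ compactly supported in $\Omega$. We may multiply $\mu$ by a constant so that $\rho(y)=1$. Operators and adjoints below refer to $g_0$. Replacing $\bar g$ by $g_0$ in $\cG$ produces only errors $O_2(\eps^2)$.

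Fix $\theta$ so that $h_1$ has $C^{2,\alpha/2}$ norm at most $C\eps^{1+\theta}$, and fix an integer $J\geq5$ with $(J-2)\theta>4$.

We first expand $Z_\mu$. Each $u\in\Lambda(g)$ can be written on $\Omega$ as
\begin{equation}\label{split}
u/u(y)=\hat u+O_2(\eps),\qquad\hat u=O_J(1).
\end{equation}
Indeed, by Lemma \ref{bounds}(ii) this holds on a larger ball with $2$ in place of $J$. If it holds with $j$ in place of $J$, then $\hat u\geq1/C$, and \eqref{yam} gives
$$c_n\Delta_{g_0}(u/u(y))=s_{g_0}\hat u-Y(g)u(y)^{p-2}\hat u^{p-1}+O_0(\eps).$$
Subtract the solution of the Dirichlet problem for the last term, which is $O_2(\eps)$. What remains is $O_{j+2}(1)$ on a slightly smaller ball. This proves \eqref{split}, with $\hat u$ depending continuously on $u$. Integrating against $\mu$,
$$\rho=\hat\rho+O_2(\eps),\qquad T=O_{J-1}(1)+O_1(\eps),$$
where $\hat\rho=O_J(1)$ and $\hat\rho\geq1/C$.

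By \eqref{chart} and Lemma \ref{low},
$$g=g_0+h_1+\cL_Vg_0+\psi g_0+O_3(\eps)+O_2(\eps^2).$$
Here $z'(\cL_Vg_0)=\cL_Vz_{g_0}=O_2(\eps)$ and $z'(\psi g_0)=-\frac{n-2}2D_0^2\psi$. Define $\mathbf Z$ by $\langle\mathbf Z,\cdot\rangle_{g_0}dV_{g_0}=\langle Z_\mu,\cdot\rangle_gdV_g$. Substituting in \eqref{Zmu}, and using $\hat\rho D_0^2\psi=D_0^2(\hat\rho\psi)+O_1(\eps)$, we obtain
\begin{equation}\label{exp}
\mathbf Z=\hat\rho\,z'(h_1)+D_0^2f+O_{J-2}(1)+O_1(\eps)+O_0(\eps^2),\qquad f=O_2(\eps).
\end{equation}

We now construct $k$. For a covector $\zeta\neq0$, let $\tau(\zeta)$ be the orthogonal projection of symmetric forms onto the trace-free ones annihilating $\zeta$. The kernel of $\tau$ is the image of the symbol of $\cG$. The symbol of $z'$, followed by $\tau$, is $\frac12|\zeta|^2\tau$. Let $\phi$ be a cutoff function in $\Omega$, equal to $1$ near $\overline{\Omega'}$. Fix classical pseudodifferential operators $P,P_{-1},P_0$ of orders $-1,-1,0$, with kernels compactly supported in $\Omega\times\Omega$, such that $P$ has principal symbol $\sqrt2\,\phi|\zeta|^{-1}\tau$ and $\cG(P_{-1}\,\cdot,P_0\,\cdot)$ has principal symbol $\phi(1-\tau)$. These depend only on the model, and have the usual mapping properties on H\"older spaces, cf.\ [16, Ch.\ 13, \S8]. Note that $PD_0^2$ has order $0$.

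Let $I$ be convolution, in the coordinates of $\Omega$, with a compactly supported mollifier at scale $\nu^{-1}=\eps^{\theta/4}$ whose moments of orders $1,\dots,J$ vanish. Put $E=1-I$. For compactly supported $f$,
\begin{equation}\label{moll}
|Ef|_1\leq C\nu^{1-j}|f|_j\quad(1\leq j\leq J),\qquad|If|_1+|I^*f|_1\leq C\nu^2\sup|f| ,
\end{equation}
and $E^*$ is uniformly bounded on $C^{1,\alpha}$. Define
$$k=-P^*E^*\,\chi\hat\rho^{-1}\,EP\,\mathbf Z .$$
Then
$$\int\langle Z_\mu,k\rangle\,dV_g=-\int\chi\hat\rho^{-1}|EP\mathbf Z|^2\,dV_{g_0}\leq0 .$$

To estimate $k$, let $w=P\hat\rho z'(h_1)$. Then $w=O_1(\eps)$ and $\sup|w|\leq C\eps^{1+\theta}$. By \eqref{exp},
$$P\mathbf Z=w+O_{J-1}(1)+O_2(\eps)+O_1(\eps^2).$$
By \eqref{moll} and the choice of $J$ and $\nu$, the operator $E$ sends each of the last three terms to $o_1(\eps)$. Also $Iw$ and $I^*(\chi\hat\rho^{-1}w)$ are $o_1(\eps)$. Hence
$$k=-P^*\chi\hat\rho^{-1}P\hat\rho\,z'(h_1)+o_2(\eps),$$
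and in particular $k=O_2(\eps)$.

Set $V'=P_{-1}(\chi h_1)$ and $\psi'=P_0(\chi h_1)$. Up to $o_2(\eps)$, the tensor $\chi h_1+k-\cG(V',\psi')$ is the result of applying
$$\chi-P^*\chi\hat\rho^{-1}P\hat\rho\,z'-\cG(P_{-1}\chi\,\cdot,P_0\chi\,\cdot)$$
to $h_1$. If $\chi$ and $\hat\rho$ are fixed smooth functions, this operator has principal symbol $\chi-\chi\tau-\chi(1-\tau)=0$. So it has order $-1$, and sends $\cN_2$ to $o_2(\eps)$. In general, $\chi$ and $\hat\rho$ lie in a fixed compact subset of $C^3$, and the operator depends continuously on them in the operator norm on $C^{2,\alpha}$. Approximating them by a finite family of smooth functions shows that the estimate $o_2(\eps)$ holds uniformly.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t2}.}
Fix $\eps$ small, in terms of $n$ and $\alpha$ only, and take $R$ from Lemma \ref{exist}. For $0<\kappa<\eps^2/2$, consider the functional
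$$Y(g)-\kappa r$$
on triples of size $r\leq\eps$. Its supremum exceeds $Y_0-\eps^3$. So by Lemma \ref{bounds}(iii) it is attained at a good triple $(\sigma,A,h)$. We claim that this triple has $r\leq\eps/2$.

Suppose $r>\eps/2$. Call a symmetric form $k$ \emph{admissible} if there are $V,\psi,a$ and a transverse-traceless $q$ such that
\begin{equation}\label{adm}
\begin{gathered}
|k|_2+|V|_3+|\psi|_2+|q|_4+|a|_5\leq\eps^{2/3},\\
|h+k-\cG(V,\psi)-\cK(q,a)|_2\leq\eps/8,\qquad|F+d_Aa|_4\leq\eps/8 .
\end{gathered}
\end{equation}
The admissible forms are a convex set. By Lemmas \ref{low} and \ref{high}, for each probability measure $\mu$ on $\Lambda(g)$ there is an admissible $k$ with $\int\langle Z_\mu,k\rangle\leq0$.

The functions $u\mapsto-\int\langle Z_u,k\rangle$, for $k$ admissible, form a convex subset of $C(\Lambda(g))$. This set meets the open convex set $\{f>-\kappa\eps/8\}$. For otherwise the Hahn--Banach theorem would give a probability measure $\mu$ with $\int\langle Z_\mu,k\rangle\geq\kappa\eps/8$ for all admissible $k$. By \eqref{dan}, some admissible $k$ therefore satisfies
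\begin{equation}\label{up}
Y(g+tk)\geq Y(g)-t\kappa\eps/8\qquad\text{for small }t>0 .
\end{equation}

Let $V,\psi,q,a$ be as in \eqref{adm} for this $k$. Let $\sigma_t$ be the hyperbolic metric conformal to $\sigma+tq$. Since $q$ is transverse-traceless, $\sigma_t=\sigma+tq+O(t^2)$. Let $A_t=A+ta$ and $\bar g_t=g_{\sigma_t,A_t}$. Let $\varphi_t=\exp(tV)$, using the exponential map of any smooth metric; this is a $C^{3,\alpha}$ diffeomorphism for small $t$. Define $h_t$ by
$$\varphi_t^*(\bar g_t+h_t)=e^{-t\psi}(g+tk).$$
The triple $(\sigma_t,A_t,h_t)$ has Yamabe constant $Y(g+tk)$. Since $\bar g$ and $a$ are of class $C^{5,\alpha}$,
\begin{align*}
\varphi_t^*h_t&=(1-t)h+t\big(h+k-\cG(V,\psi)-\cK(q,a)\big)-t\psi h+o(t)&&\text{in }C^{2,\alpha},\\
F_{A_t}&=(1-t)F+t(F+d_Aa)+o(t)&&\text{in }C^{4,\alpha}.
\end{align*}
The norm of $h_t$ with respect to $\bar g_t$ equals that of $\varphi_t^*h_t$ with respect to $\varphi_t^*\bar g_t$. Passing to the norms defined by $\bar g$, $\sigma$ and $A$ costs a factor at most $1+Ct\eps^{2/3}+o(t)$. So the new triple has size
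$$r_t\leq(1-t)r+t\eps/8+Ct\eps^{5/3}+o(t)\leq r-t\eps/4$$
for small $t>0$. Together with \eqref{up}, this shows that $Y-\kappa r$ increases by at least $t\kappa\eps/8$. This contradiction proves the claim.

Now let $\kappa\to0$. By Lemma \ref{bounds}(iii), we obtain a good triple of size at most $\eps/2$ which maximizes $Y$ among all triples of size at most $\eps$. Varying $h$ alone shows that its metric $g$ is a local maximum of $Y$ in the $C^{2,\alpha}$ topology. The same is then true of any Yamabe metric $\gamma\in[g]$, and $Y(\gamma)\geq Y_0-\eps^3>0$.

It remains to prove smoothness. By \eqref{dan}, no function $u\mapsto-\int\langle Z_u,k\rangle$ is positive on all of $\Lambda(\gamma)$. The Hahn--Banach theorem then gives a probability measure $\mu$ on $\Lambda(\gamma)$ with $Z_\mu=0$, as in [11]. By \eqref{Zmu},
\begin{equation}\label{EL}
{\rm Ric}_\gamma=\frac{Y(\gamma)}n\,\gamma+\rho^{-1}\big(D_0^2\rho-c_nT^\circ\big).
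\end{equation}
Harmonic coordinates for $\gamma$ are $C^{3,\alpha}$, and $\gamma$ is $C^{2,\alpha}$ in them [7]. Suppose $\gamma$ is $C^{j,\alpha}$ in these coordinates, with $j\geq2$. The functions $u\in\Lambda(\gamma)$ satisfy
$$-c_n\gamma^{ab}\partial_a\partial_bu=Y(\gamma)(u^{p-1}-u),$$
and so are uniformly bounded in $C^{j+2,\alpha}$. By \eqref{EL}, ${\rm Ric}_\gamma$ is $C^{j-1,\alpha}$, and hence $\gamma$ is $C^{j+1,\alpha}$, again by [7]. Thus the harmonic charts form a smooth atlas in which $\gamma$ is smooth.

This atlas is $C^{3,\alpha}$ compatible with the given one, so by Whitney's theorem the two smooth structures are diffeomorphic. The diffeomorphism is a $C^{3,\alpha}$ self-map of $M$. Pulling back by it gives a smooth Yamabe metric on $M$ which is still a local maximum in $C^{2,\alpha}$. Finally, an Einstein metric in its class would have positive Ricci curvature, which is impossible since $\pi_1(M)$ is infinite. \qed

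\medskip

Since $z_\gamma\neq0$, formula \eqref{dan} with $u=1$ shows that the one-sided derivative of $Y$ at $\gamma$ in the direction $z_\gamma$ is negative. In the opposite direction it is non-positive, by maximality. So $Y$ is not differentiable at $\gamma$.

For $n=3$ the construction breaks down, since $\Sigma\times S^1$ has no metric of positive scalar curvature. Whether local maxima are Einstein in that dimension remains open. So does the question of whether the classes in Theorem \ref{t2} realize the Yamabe invariant $\sup Y$ of $\Sigma\times\RP^{n-2}$.

\end{document}
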